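\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Pro}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\numberwithin{equation}{section}
\def\C{\mathbb{C}}\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}\def\P{\mathbb{P}}
\def\A{\mathcal{A}}\def\L{\mathcal{L}}
\def\G{\Gamma}\def\e{\varepsilon}

\title{$K$-theory of the unconditional and reduced algebras of groups acting on CAT(0) 2-complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\G$ be a group acting properly and cocompactly on a piecewise Euclidean CAT(0) complex of dimension two. We show that the canonical map $\A(\G)\to C^*_r(\G)$ from Lafforgue's unconditional completion to the reduced group $C^*$-algebra induces an isomorphism on $K$-theory. Consequently, $\G$ and all its subgroups satisfy the Baum--Connes conjecture, and the torsion-free ones satisfy the Kadison--Kaplansky conjecture. There is no restriction on the angles or the links, and the groups may have property (T). The result extends to lattices in products of such complexes. The proof does not use property RD. It expresses convolution norms through entropy and studies stationary paths near the Tits boundary.
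\end{abstract}

\section{Introduction}

A group algebra has several useful completions, and much of higher index theory rests on knowing when two of them have the same $K$-theory. For the maximal and reduced completions this is the subject of J. Cuntz's $K$-amenability \cite{Cu}. N. Higson and G. Kasparov \cite{HK} proved that the quotient map $\lambda:C^*_{\max}(\G)\to C^*_r(\G)$ induces an isomorphism on $K$-theory when $\G$ is a-T-menable, and that such groups satisfy the Baum--Connes conjecture.

The corresponding comparison for Roe algebras is now well developed. J. \v{S}pakula and R. Willett \cite{SW} treated spaces which coarsely embed into Hilbert space. L. Guo, Z. Luo, Q. Wang and Y. Zhang \cite{GLWZ} extended their theorem to spaces with an A-by-CE coarse fibration, and so transferred the coarse Baum--Connes conjecture from one completion to the other. J. Deng and G. Tian \cite{DT}, and B. Fu, K. Li and J. Zhang \cite{FLZ}, have since shown that the two completions coincide exactly for spaces with property A.

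For groups, this kind of transfer stops at property (T): the Kazhdan projection of an infinite Kazhdan group gives a nonzero class in the kernel of $\lambda_*$. V. Lafforgue \cite{La02} found a substitute for $C^*_{\max}(\G)$, the completion $\A(\G)$ of $\C\G$ in the norm $f\mapsto\|\,|f|\,\|_r$. He computed its $K$-theory for a class containing all CAT(0) groups. For these groups the Baum--Connes conjecture therefore asks whether the canonical map
$$\iota:\A(\G)\longrightarrow C^*_r(\G)$$
induces an isomorphism on $K$-theory.

The standard way to prove this is to establish property RD. That has been done, for instance, for groups acting geometrically on $\widetilde A_2$-buildings \cite{RRS}, for cocompact lattices in $SL_3(\R)$ and $SL_3(\C)$ \cite{La00}, for cubical groups \cite{CR}, and for certain 2-complexes of intermediate rank \cite{BP}. Hyperbolic groups satisfy the conjecture by \cite{La02,MY}. These arguments depend on the particular geometry. To our knowledge the conjecture has remained open for fundamental groups of finite nonpositively curved 2-complexes. In this paper we prove it for all of them.

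By a \emph{2-complex} we mean a proper CAT(0) piecewise Euclidean complex of dimension at most two, with finitely many isometry types of cells.

\begin{Def}\label{adm}
A discrete group $\G$ is \emph{admissible} if it acts by isometries on unbounded proper CAT(0) spaces $Y_1,\dots,Y_r$ in such a way that
\begin{enumerate}
\item[(1)] the diagonal action on $X=Y_1\times\dots\times Y_r$ is proper and cocompact;
\item[(2)] each factor is a 2-complex or is Gromov hyperbolic.
\end{enumerate}
\end{Def}

The main case is that of a single 2-complex. It includes the infinite groups defined by finite nonpositively curved piecewise Euclidean 2-complexes of finite groups, and cocompact lattices of Euclidean buildings of rank two. Many of these have property (T). We prove the following.

\begin{Thm}\label{main}
{\it Let $\Lambda$ be a subgroup of an admissible group. Then every matrix over $\C\Lambda$ has the same spectrum over $\A(\Lambda)$ as over $C^*_r(\Lambda)$, and
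$$\iota_*:K_*(\A(\Lambda))\to K_*(C^*_r(\Lambda))$$
is an isomorphism.}
\end{Thm}

The Baum--Connes assembly map $\mu$ is the composition
$$K_*^{\rm top}(\Lambda)\xrightarrow{\ \mu_\A\ }K_*(\A(\Lambda))\xrightarrow{\ \iota_*\ }K_*(C^*_r(\Lambda)),$$
and the first arrow is governed by the next theorem.

\begin{Thm}[V. Lafforgue \cite{La02}]\label{laff}
{\it If a discrete group acts properly by isometries on a uniformly locally finite, weakly geodesic, strongly bolic metric space, then $\mu_\A$ is an isomorphism.}
\end{Thm}

An orbit of a proper cocompact action on a CAT(0) space is such a metric space (see \cite{BK,KS}). We deduce:

\begin{Cor}\label{cor}
{\it Every subgroup $\Lambda$ of an admissible group satisfies the Baum--Connes conjecture. In particular, $\lambda_*:K_*(C^*_{\max}(\Lambda))\to K_*(C^*_r(\Lambda))$ is split surjective. If $\Lambda$ is torsion-free, then $C^*_r(\Lambda)$ has no idempotents other than $0$ and $1$.}
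\end{Cor}

The proof rests on two estimates. The first holds for every CAT(0) group. It says that the operator norm of a nonnegative function is close to its $\ell^2$-norm, provided that it is almost attained in a ball of controlled radius. The second produces such balls for the coefficients of high powers of a fixed element. For this we refine near-optimal test vectors to a stationary path, and use the geometry of the Tits boundary to find a point which can be predicted from either end of the path.

Several ideas are borrowed. The passage from norms to entropy is the usual Gibbs duality (compare \cite{CC}), and the stationary limit is modelled on the subadditive variational principle \cite{CFH}. Closed polygons are also counted in \cite{RRS,La00}. Averaging distance functions and passing to a transverse space come from \cite{AB,Cap}. The decisive geometric input is a theorem of X. Xie \cite{Xie} on flat sectors.

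Section 2 collects what we need on completions, entropy and CAT(0) spaces. In Section 3 we compare the growth rates of the operator norm and the $\ell^2$-norm. Section 4 deduces the main theorem.

We do not prove property RD, nor the conjecture with coefficients, and we do not reach all CAT(0) groups. Condition (2) of Definition \ref{adm} enters only through Lemma \ref{germs}, which suggests the following question.

\medskip
{\bf Problem:} Is $\iota_*$ an isomorphism for every CAT(0) group, and in particular for the fundamental group of every closed nonpositively curved manifold?

\section{Preliminaries}

Throughout Sections 2 and 3, $\G$ acts properly and cocompactly on a proper CAT(0) space $X$ with base point $o$. Fix $D$ such that every point of $X$ is within $D$ of $\G o$. Since $\G$ is quasi-isometric to $X$ and grows at most exponentially, there are $h,B>0$ such that
\begin{equation}\label{growth}
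\sum_{\gamma\in\G}e^{-h\,d(\gamma o,q)}\le e^B\qquad\text{for all }q\in X.
\end{equation}

For $f\in\C\G$, let $\|f\|_r$ be its norm as a convolution operator on $\ell^2(\G)$, so that $\|f\|_2\le\|f\|_r$. The Banach algebra $\A(\G)$ is the completion of $\C\G$ in the norm $\|f\|_\A=\|\,|f|\,\|_r$. We shall use the following density theorem.

\begin{Thm}[B. Nica \cite{Ni}]\label{nica}
{\it Let $\phi:A\to A'$ be a continuous unital homomorphism of Banach algebras with dense image, and let $A_0\subset A$ be a dense subalgebra. If every square matrix over $A_0$ has the same spectrum as its image under $\phi$, then $\phi$ induces an isomorphism on $K$-theory.}
\end{Thm}

Next we turn to entropy. We write $H$ for the Shannon entropy of a random variable with finite range; conditioning variables may be arbitrary. For nonnegative numbers $a_i$ and a random index $I$, Gibbs' inequality states that
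\begin{equation}\label{gibbs}
\log\sum_i a_i\ \ge\ \E\log a_I+H(I),
\end{equation}
with equality when the law of $I$ is proportional to $(a_i)$. We also use
\begin{equation}\label{cond}
H(a\mid b,c)\ge H(a\mid c)-H(b\mid c).
\end{equation}
If $c$ is $\G$-valued and $\phi$ takes values in $X$, then \eqref{growth} and \eqref{gibbs} give
\begin{equation}\label{dist}
H(c\mid w)\le h\,\E\,d(co,\phi(w))+B.
\end{equation}

\begin{Def}
A \emph{pair} is a random element $(x,y)$ of $\G\times\G$ with finite range. It has \emph{radius at most $L$} if $xo$ and $yo$ always lie within $L$ of $o$. For a finitely supported function $g\ge0$ on $\G$, the \emph{value} of the pair is
$$V_g(x,y)=\E\log g(x^{-1}y)+\tfrac12\big(H(y\mid x)+H(x\mid y)\big).$$
\end{Def}

\begin{Lem}\label{dual}
{\it $\log\|g\|_r=\sup V_g(x,y)$, the supremum being over all pairs.}
\end{Lem}

\begin{proof}
The norm is the supremum of $\sum_{x,y} u(x)g(x^{-1}y)v(y)$ over finitely supported nonnegative unit vectors $u,v$. By \eqref{gibbs}, the logarithm of this sum is the maximum over pairs of
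$$\E\log u(x)+\E\log g(x^{-1}y)+\E\log v(y)+H(x,y).$$
Again by \eqref{gibbs}, $\E\log u(x)\le-\frac12H(x)$, with equality when $u^2$ is the law of $x$. The same holds for $v$. Finally, $H(x,y)-\frac12H(x)-\frac12H(y)=\frac12(H(y\mid x)+H(x\mid y))$.
\end{proof}

\begin{Lem}\label{mid}
{\it Let $0\le g'\le g*g$, and let $(x,y)$ be a pair with $V_{g'}(x,y)>-\infty$. There is a random element $z$, jointly distributed with $(x,y)$, such that}
$$V_{g'}(x,y)\le V_g(x,z)+V_g(z,y).$$
\end{Lem}

\begin{proof}
Given $(x,y)$, choose $z$ with probability proportional to $g(x^{-1}z)g(z^{-1}y)$. The equality case of \eqref{gibbs} gives
$$\E\log g'(x^{-1}y)\le\E\log g(x^{-1}z)+\E\log g(z^{-1}y)+H(z\mid x,y).$$
Moreover, $H(y\mid x)+H(z\mid x,y)=H(z,y\mid x)\le H(z\mid x)+H(y\mid z)$. Average this inequality with the one obtained by exchanging $x$ and $y$.
\end{proof}

We now recall some facts about a proper CAT(0) space $Y$; see \cite[Chapter II.9]{BH}. A finitely supported probability measure $\mu$ on $Y$ has a barycenter $\operatorname{bar}\mu$, the minimizer of $q\mapsto\int d(q,\cdot)^2d\mu$. If $\operatorname{var}\mu$ denotes the minimum, then \cite{St}
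\begin{equation}\label{var}
\int d(q,\cdot)^2\,d\mu\ge\operatorname{var}\mu+d(q,\operatorname{bar}\mu)^2\qquad(q\in Y).
\end{equation}
For $\xi\in\partial Y$, let $\rho_{p,\xi}$ be the ray from $p$ to $\xi$. Let $\rho_\xi$ be the ray from the base point, and $b_\xi$ the Busemann function. The angle metric on $\partial Y$ is denoted by $\angle$. We have
\begin{equation}\label{slope}
\lim_{t\to\infty}b_\xi(\rho_\eta(t))/t=-\cos\angle(\xi,\eta).
\end{equation}

If $\theta=\angle(\xi,\eta)$ lies in $(0,\pi)$, there is a unique Tits geodesic $[\xi,\eta]$. Let $\eta'$ be the point on it at angle $\alpha\in(0,\theta]$ from $\xi$. Then
\begin{equation}\label{sector}
d\Big(\rho_{\rho_\eta(t),\,\xi}\Big(\frac{\sin(\theta-\alpha)}{\sin\alpha}\,t\Big),\ \rho_{\eta'}\Big(\frac{\sin\theta}{\sin\alpha}\,t\Big)\Big)=o(t).
\end{equation}
Indeed, in any asymptotic cone at the base point, the rays to the points of $[\xi,\eta]$ form a flat sector. The rescaled rays from $\rho_\eta(t)$ to $\xi$ converge to a ray asymptotic to one side of this sector, hence to the parallel ray inside it. So \eqref{sector} reduces to the law of sines.

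\begin{Thm}[B. Kleiner \cite{Kl}, X. Xie \cite{Xie}]\label{xie}
{\it Let $Y$ be a 2-complex.
\begin{enumerate}
\item[(1)] Closed balls of radius less than $\pi/2$ in the Tits boundary are $\R$-trees.
\item[(2)] If $c:[0,l]\to\partial Y$ is a Tits geodesic with $l\le\pi$, and $0<\e<l/2$, then $c([\e,l-\e])$ is the ideal boundary of an isometrically embedded Euclidean sector in $Y$.
\end{enumerate}}
\end{Thm}

Finally, we need property A as a tool. It is listed as unknown for CAT(0) groups in \cite{BCGO}, so we include a proof. The argument uses square summability in the manner of S. Kakutani \cite{Ka}.

\begin{Pro}\label{propA}
{\it The group $\G$ has property A.}
\end{Pro}

\begin{proof}
Let $Z$ be a maximal 1-separated subset of $X\times\R$; it has bounded geometry. For $q\in X\times\R$, let $\psi(q)\in\ell^2(Z)$ be the normalization of $z\mapsto\max(0,2-d(q,z))$. The map $\psi$ is $K$-Lipschitz for some $K$. Fix $s>0$, let $R$ be large compared with $s$ and $K$, and choose $z_0\in Z$ at distance at least $4R$ from $X\times\{0\}$.

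For $x\in X\times\{0\}$, let $q_x(z)$ be the point of $[z,x]$ at distance $\min(4,d(z,x))$ from $z$. Consider the Markov chain which starts at $z_0$ and jumps from $z$ to $z'$ with probability $\psi(q_x(z))(z')^2$. While its distance to $x$ is at least $4$, each step lowers that distance by between $2$ and $6$. Afterwards the chain stays within $4$ of $x$. Put $\chi(t)=\max(0,1-|t-2R|/R)$ and
$$\mu_x=\E\sum_t\chi(d(z_t,x))\,\delta_{z_t}.$$
This measure is supported within $3R$ of $x$ and has mass at least $R/12-1$.

Let $d(x,y)\le s$. Stop the chains for $x$ and for $y$ on their first entry into the closed ball of radius $R/2$ about $x$. The stopped paths determine $\mu_x$ and $\mu_y$. Outside this ball, convexity of the metric gives $d(q_x(z),q_y(z))\le8s/d(z,x)$, so
$$\langle\psi(q_x(z)),\psi(q_y(z))\rangle\ge1-32K^2s^2/d(z,x)^2.$$
Every transition which is possible for both chains lowers the distance to $x$ by at least $2$. By induction on this distance, the Hellinger affinity of the two stopped path laws is at least
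$$1-32K^2s^2\sum_{j\ge0}(R/2+2j)^{-2}=1-O(s^2/R).$$
Their total variation distance is therefore $O(s/\sqrt R)$.

A path of either chain has $O(R)$ points at which one of the weights $\chi(d(\cdot,x))$ and $\chi(d(\cdot,y))$ is nonzero. These weights differ by at most $s/R$. Hence $\|\mu_x-\mu_y\|_1=O(s\sqrt R)$, and the normalized measures differ by $O(s/\sqrt R)$. Pushing them forward to $\G$ by a nearest point map gives property A.
\end{proof}

By \cite{HR}, there are thus a compact metrizable $\G$-space $\Omega_0$ and continuous maps $m_j:\Omega_0\to\operatorname{Prob}(\G)$ such that
\begin{equation}\label{amen}
\lim_{j\to\infty}\ \sup_{\omega\in\Omega_0}\|m_j(\gamma\omega)-\gamma m_j(\omega)\|_1=0\qquad\text{for every }\gamma\in\G.
\end{equation}

\section{Growth rates of submultiplicative sequences}

In this section $n$ ranges over the powers of $2$. A sequence $(g_n)$ of finitely supported nonnegative functions on $\G$ is \emph{submultiplicative} if $g_{2n}\le g_n*g_n$ for all $n$. In that case $\frac1n\log\|g_n\|_r$ decreases to a limit $\tau\in[-\infty,\infty)$. Our aim is the following result.

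\begin{Thm}\label{rates}
{\it If $\G$ is admissible and $(g_n)$ is submultiplicative, then}
$$\lim_{n\to\infty}\|g_n\|_2^{1/n}=\lim_{n\to\infty}\|g_n\|_r^{1/n}.$$
\end{Thm}

We begin with an inequality which holds for every CAT(0) group.

\begin{Pro}\label{block}
{\it Let $g\ge0$ be finitely supported and nonzero. Let $(x,y)$ be a pair of radius at most $L$, and put $\delta=\log\|g\|_r-V_g(x,y)$. Then for every integer $J\ge1$,}
$$\log\|g\|_r\le\log\|g\|_2+2^J\delta+\frac{2hL}{\sqrt J}+hD+B.$$
\end{Pro}

\begin{proof}
We may assume that $\delta$ is finite. It is nonnegative by Lemma \ref{dual}. Let $w_0,w_1,\dots$ be the Markov chain which starts with the law of $x$, and applies alternately the conditional law of $y$ given $x$ and that of $x$ given $y$. Each $(w_{2t},w_{2t\pm1})$ has the law of $(x,y)$, and the chain is stationary under the shift by two.

\emph{Step 1: a center which can be predicted from either end.} For $m=2^j$ with $j\ge1$, put
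$$\mu=\frac1m\sum_{t=1}^m\delta_{w_to},\qquad \mu'=\frac1m\sum_{t=m+1}^{2m}\delta_{w_to},\qquad v_j=\E\operatorname{var}\mu\in[0,L^2].$$
Apply \eqref{var} to $\mu$ and to $\mu'$ at the barycenter of $\frac12(\mu+\mu')$. This gives
$$v_{j+1}\ge v_j+\tfrac14\,\E\,d(\operatorname{bar}\mu,\operatorname{bar}\mu')^2.$$
So we may fix $j\le J$ with $\E\,d(\operatorname{bar}\mu,\operatorname{bar}\mu')\le2L/\sqrt J$.

The two barycenters are conditionally independent given $w_m$. Each of them is therefore within $2L/\sqrt J$, in expectation, of some function of $w_m$. By stationarity, the statement for $\mu'$ shows that $\operatorname{bar}\mu$ is equally close to some function of $w_0$.

Let $W=(w_0,\dots,w_m)$. Choose $c=c(W)\in\G$ such that $d(co,\operatorname{bar}\mu)\le D$ and $c(\gamma W)=\gamma c(W)$ for all $\gamma$. To do this, choose $c$ on paths with $w_0=1$ and translate. By \eqref{dist},
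\begin{equation}\label{Hc}
H(c\mid w_0),\ H(c\mid w_m)\ \le\ \frac{2hL}{\sqrt J}+hD+B.
\end{equation}

\emph{Step 2: counting paths.} Put $\check g(\gamma)=g(\gamma^{-1})$ and $G=g*\check g*\dots*g*\check g$, with $m$ factors. Let $\overline W$ be the sequence of increments of $W$. Let $F(\overline W)$ be the product of their weights, taken alternately from $g$ and $\check g$. Pair $G$ with the unit vector whose square is the law of $w_0^{-1}w_m$. By \eqref{gibbs},
$$\log\|G\|_2\ge\E\log F+H(\overline W)-\tfrac12H(w_0^{-1}w_m).$$
This holds for any law on paths, so we may apply it after conditioning on a value of $c$.

Once $c$ is fixed, equivariance shows that $\overline W$ determines $W$. Also $H(w_0^{-1}w_m\mid c)\le H(w_0\mid c)+H(w_m\mid c)$. Averaging over $c$ and using \eqref{cond}, we obtain
\begin{align*}
\log\|G\|_2&\ge\E\log F+\tfrac12H(W\mid w_0,c)+\tfrac12H(W\mid w_m,c)\\
&\ge\E\log F+\tfrac12\big(H(W\mid w_0)+H(W\mid w_m)\big)-\tfrac12\big(H(c\mid w_0)+H(c\mid w_m)\big).
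\end{align*}
By the Markov property, the first two terms on the last line add up to $mV_g(x,y)=m\log\|g\|_r-m\delta$. On the other hand, $\|G\|_2\le\|g\|_r^{m-1}\|g\|_2$. The proposition now follows from \eqref{Hc} and $m\le2^J$.
\end{proof}

To apply this, we need near-optimal pairs whose radius grows only linearly.

\begin{Pro}\label{local}
{\it Let $\G$ be admissible, and let $(g_n)$ be submultiplicative with $\tau>-\infty$. There are a constant $C$ and, for each $n$, a pair of radius at most $Cn$ whose value for $g_n$ is at least $\log\|g_n\|_r-o(n)$.}
\end{Pro}

The proof of Proposition \ref{local} occupies the rest of the section. We first show that it implies the theorem.

\begin{proof}[Proof of Theorem \ref{rates}]
Since $\|g_n\|_2\le\|g_n\|_r$, we may assume that $\tau>-\infty$. Propositions \ref{block} and \ref{local} give, for each fixed $J$,
$$\limsup_{n\to\infty}\frac{\log\|g_n\|_r-\log\|g_n\|_2}{n}\le\frac{2hC}{\sqrt J}.$$
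Let $J\to\infty$.
\end{proof}

From now on $X=Y_1\times\dots\times Y_r$ is as in Definition \ref{adm}. Replacing $g_n$ by $e^{-n\tau}g_n$, we assume that $\tau=0$. Thus
$$0\le\log\|g_n\|_r=o(n).$$

Our first task is to construct a stationary path. Put $S=\{1\}\cup\operatorname{supp}g_1$, and let $\Z_2$ denote the 2-adic integers. Define
$$\Omega=\Omega_0\times\partial Y_1\times\dots\times\partial Y_r,\qquad\Theta=S^\Z\times\Omega\times\Z_2.$$
Both spaces are compact and metrizable. A point $((s_t),\omega,a)$ of $\Theta$ is called a \emph{trajectory}. Associated with it are
$$x_0=1,\qquad x_t=x_{t-1}s_t,\qquad\omega_t=x_t^{-1}\omega\qquad(t\in\Z).$$
The shift is the homeomorphism $T((s_t),\omega,a)=((s_{t+1}),\omega_1,a+1)$.

For each $n$, let $u=u_n$ be the integer in $(-n,0]$ with $u\equiv-a\pmod n$. Put $v=u+n$ and $\gamma_n=x_u^{-1}x_v$. Given a probability measure $\P$ on $\Theta$ and an event $E$ of positive probability, define
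$$U_n(E)=\E\log g_n(\gamma_n)+\tfrac12\big(H(\gamma_n\mid\omega_u)+H(\gamma_n\mid\omega_v)\big),$$
where all terms are computed for $\P$ conditioned on $E$.

\begin{Lem}\label{stat}
{\it There is a $T$-invariant probability measure $\P$ on $\Theta$ such that $U_n(\Theta)\ge0$ for every $n$.}
\end{Lem}

\begin{proof}
Let $N$ be a power of $2$. By Lemma \ref{dual}, there is a pair $(z_0,z_N)$ whose value for $g_N$ is at least $-1$. Insert midpoints repeatedly by Lemma \ref{mid}. This produces a random path $z_0,\dots,z_N$ with increments in $S$ such that
\begin{equation}\label{blocks}
\sum_{0\le k<N/n}V_{g_n}(z_{kn},z_{(k+1)n})\ge-1\qquad\text{for every }n\le N.
\end{equation}
Extend the path by constant steps in both directions. Fix $\omega^*\in\Omega$, and choose $i$ uniformly in $\{0,\dots,N-1\}$, independently of the path. Let $\P_N$ be the law of
$$\big((z_{i+t-1}^{-1}z_{i+t})_{t\in\Z},\ z_i^{-1}\omega^*,\ i\big).$$
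Any weak limit point $\P$ of these measures is $T$-invariant.

Under $\P_N$, the interval $[i+u,i+v]$ is a uniformly chosen block $[kn,(k+1)n]$. The variables $\omega_u$ and $\omega_v$ are functions of $z_{kn}$ and $z_{(k+1)n}$ respectively. Since conditioning lowers entropy, \eqref{blocks} gives $U_n(\Theta)\ge-n/N$ for $\P_N$.

The function $\gamma_n$ is locally constant on $\Theta$, and lies in $\operatorname{supp}g_n$ almost surely for $\P_N$. So the expectation in $U_n$ passes to the limit. The entropy $H(\gamma_n\mid\omega_u)$ is the infimum of $\E[-\log q(\gamma_n,\omega_u)]$ over continuous, strictly positive probability kernels $q$. It is therefore upper semicontinuous in the measure, and so is $H(\gamma_n\mid\omega_v)$. The lemma follows.
\end{proof}

We fix this measure $\P$. For the next two lemmas, $Y$ is one of the factors, and $o$ also denotes the projection of the base point to $Y$. The action of $\G$ on $Y$ is cocompact.

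For $\xi\in\partial Y$, the \emph{transverse distance} is the pseudometric
$$d_\xi(p,q)=\lim_{t\to\infty}d\big(\rho_{p,\xi}(t+b_\xi(p)),\ \rho_{q,\xi}(t+b_\xi(q))\big).$$
The limit exists because the expression is bounded and convex in $t$. We have $d_\xi\le2d$, and $d_\xi$ vanishes along every ray to $\xi$. Let $\mathcal B_\xi$ be the pointwise closed convex hull of the functions
$$p\mapsto d_\xi(p,z)-d_\xi(o,z)\qquad(z\in Y).$$
Given $\beta\in\mathcal B_\xi$, we call $\eta\in\partial Y$ \emph{descending} if
$$0<\angle(\xi,\eta)<\pi\qquad\text{and}\qquad\limsup_{t\to\infty}\beta(\rho_\eta(t))/t\le0.$$
Two Tits geodesics from $\xi$ have the same \emph{germ} if they share an initial arc of positive length.

\begin{Lem}\label{germs}
{\it For any $\xi\in\partial Y$ and $\beta\in\mathcal B_\xi$, the geodesics $[\xi,\eta]$ with $\eta$ descending have at most two germs.}
\end{Lem}

\begin{proof}
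If $Y$ is hyperbolic, distinct boundary points make angle $\pi$, and there is nothing to prove. Let $Y$ be a 2-complex.

We first check that $d_\xi$ is 0-hyperbolic. Take four points of $Y$, move them along their rays to a common level $b_\xi=-t$, and translate them by elements of $\G$ into a fixed compact set. As $t\to\infty$ along a subsequence, the four translated rays converge to parallel lines, whose mutual distances are the original $d_\xi$-distances. These lines lie in a convex subset $\R\times Z$ of $Y$ \cite[II.2.14]{BH}.

The spaces of directions of $Y$ are graphs. So the suspension of each space of directions of $Z$ embeds isometrically in a graph, which forces every angle in $Z$ to be $0$ or $\pi$. By the first variation formula, the distance to a point of $Z$ has one-sided slopes $\pm1$ along every geodesic. Being convex, it has the form $|s-s_0|+\mathrm{const}$. Hence every triangle in $Z$ is a tripod, and $d_\xi$ is 0-hyperbolic.

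Now suppose that $\eta_1,\eta_2,\eta_3$ are descending and have distinct germs. Choose $\alpha>0$ with $2\alpha$ smaller than $\pi/2$ and than each $\angle(\xi,\eta_i)$. Let $\eta_i'\in[\xi,\eta_i]$ be at angle $\alpha$ from $\xi$. Since $\beta$ is Lipschitz and constant along rays to $\xi$, \eqref{sector} shows that $\eta'_i$ is descending.

For $i\ne j$, Theorem \ref{xie}(1) shows that the initial arcs of length $2\alpha$ of $[\xi,\eta_i]$ and $[\xi,\eta_j]$ join to form a Tits geodesic. By Theorem \ref{xie}(2), its subarc from $\eta_i'$ to $\eta_j'$ bounds a flat sector. The bisector of this sector points to $\xi$, and on the sector $d_\xi$ is the distance measured perpendicularly to the bisector. Writing $p_i=\rho_{\eta'_i}(t)$, we conclude that
$$d_\xi(o,p_i)=t\sin\alpha+O(1),\qquad d_\xi(p_i,p_j)=2t\sin\alpha+O(1).$$

The Gromov products $(p_i|p_j)$, taken at $o$ with respect to $d_\xi$, are therefore bounded by a constant $M$ independent of $t$. By 0-hyperbolicity, for any $z\in Y$ at most one of the products $(p_i|z)$ exceeds $M$, and that one is at most $d_\xi(o,p_i)$. Consequently
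$$\sum_{i=1}^3\big(d_\xi(p_i,z)-d_\xi(o,z)\big)=\sum_{i=1}^3\big(d_\xi(o,p_i)-2(p_i|z)\big)\ge t\sin\alpha-O(1),$$
uniformly in $z$. This inequality passes to convex combinations and to pointwise limits. Thus $\sum_i\beta(p_i)\ge t\sin\alpha-O(1)$, which is impossible when all three $\eta'_i$ are descending.
\end{proof}

For a trajectory, let $y_t=x_to\in Y$, and let $\xi=\xi(\omega)$ be the coordinate of $\omega$ in $\partial Y$.

\begin{Lem}\label{predict}
{\it There are sets $\L_1(\omega)\subset\L_2(\omega)\subset\dots\subset\partial Y$, depending measurably on $\omega$, with $\xi(\omega)\in\L_j(\omega)$ and $|\L_j(\omega)|\le j^2+1$, such that almost every trajectory has the following property for some $j$ and some sign $\sigma$:
\begin{enumerate}
\item[$(*)$] as $t\to+\infty$, the segment $\rho_{y_{\sigma t},\xi}([0,jt])$ comes within distance $o(t)$ of the union of the rays from $o$ to the points of $\L_j(\omega)$.
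\end{enumerate}}
\end{Lem}

\begin{proof}
\emph{Step 1: an invariant function.} Regard the maps $m_k$ of \eqref{amen} as defined on $\Omega$, and put
$$\beta^k_\omega(p)=\sum_{\gamma\in\G}m_k(\omega)(\gamma)\,\big(d_{\xi}(p,\gamma o)-d_{\xi}(o,\gamma o)\big).$$
These functions are measurable in $\omega$, are 2-Lipschitz in $p$, and vanish at $o$. Apply weak compactness and Mazur's lemma in $L^2$ of the law of $\omega$, for $p$ in a countable dense set. We obtain convex combinations of the tails of $(\beta^k_\omega)$ which converge pointwise, for almost every $\omega$, to some $\beta_\omega\in\mathcal B_\xi$.

Each $\omega_t$ has the same law as $\omega$. So \eqref{amen} gives, almost surely,
$$\beta_{\omega_t}(p)=\beta_\omega(x_tp)-\beta_\omega(x_to)\qquad(t\in\Z,\ p\in Y).$$
It follows that $\beta_\omega(y_t)$ is a Birkhoff sum of a bounded function on $\Theta$. The same is true of $b_\xi(y_t)-b_\xi(o)$. By the ergodic theorem, each of $\beta_\omega(y_t)/t$ and $b_\xi(y_t)/t$ converges almost surely, to the same limit as $t\to+\infty$ and as $t\to-\infty$.

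\emph{Step 2: the ends of the path.} By Kingman's theorem, $d(o,y_t)/|t|$ converges almost surely to the same number $\ell$ in both directions. If $\ell=0$, then $(*)$ is trivial.

If $\ell>0$, the theorem of A. Karlsson and G. Margulis \cite{KM}, applied on ergodic components, gives points $\eta^\pm\in\partial Y$ with
$$d(y_{\pm t},\rho_{\eta^\pm}(\ell t))=o(t).$$
By \eqref{slope} and Step 1,
$$\angle(\xi,\eta^+)+\angle(\xi,\eta^-)=\pi.$$
If $\eta^\sigma=\xi$ for one of the signs, then $(*)$ holds for that sign, since $\xi\in\L_j(\omega)$.

In the remaining case both angles lie in $(0,\pi)$. By Step 1, the limits of $\beta_\omega(y_t)/t$ and $\beta_\omega(y_{-t})/t$ as $t\to+\infty$ are opposite. We can therefore choose $\sigma$ measurably so that $\eta^\sigma$ is descending for $\beta_\omega$.

\emph{Step 3: the lists.} In this remaining case, and when $1/i<\angle(\xi,\eta^\sigma)$, let $\zeta_i$ be the point of $[\xi,\eta^\sigma]$ at angle $1/i$ from $\xi$. It is measurable by \eqref{sector}. In all other cases put $\zeta_i=\xi$. Let $\L_j(\omega)$ consist of $\xi$ together with the atoms of mass at least $1/j$ of the conditional laws of $\zeta_1,\dots,\zeta_j$ given $\omega$.

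Fix $\omega$, and choose a geodesic representing each of the at most two germs of Lemma \ref{germs}. For almost every trajectory over $\omega$ in the remaining case, and for all large $i$, the point $\zeta_i$ lies at angle $1/i$ on one of these two geodesics. For each $i$ there are only two such points, and those which are not atoms of the conditional law of $\zeta_i$ are taken with probability zero. So almost surely $\zeta_i\in\L_j(\omega)$ for some $i$ with $1/i<\angle(\xi,\eta^\sigma)$, and for all large $j$.

Apply \eqref{sector} with $\eta=\eta^\sigma$ and $\eta'=\zeta_i$. Replacing $\rho_{\eta^\sigma}(\ell t)$ by $y_{\sigma t}$ moves the ray to $\xi$ by $o(t)$. Hence $(*)$ holds once $j$ is large enough.
\end{proof}

We return to the product $X$. For an integer $j$ and $\sigma\in\{\pm\}^r$, let $G_{j,\sigma}\subset\Theta$ be the set where $(*)$ holds in every factor, with this $j$ and with the corresponding sign. Let $\mathcal I$ be the $\sigma$-algebra of $T$-invariant sets, and put
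$$E_{j,\sigma}=\{\P(G_{j,\sigma}\mid\mathcal I)>0\}.$$
By Lemma \ref{predict}, these countably many sets cover $\Theta$ up to a null set.

\begin{Lem}\label{center}
{\it Let $E\subset E_{j,\sigma}$ have positive probability. There are a constant $C$ and, for each $n$, a pair of radius at most $Cn$ whose value for $g_n$ is at least $U_n(E)-o(n)$.}
\end{Lem}

\begin{proof}
Fix $\e\in(0,1/4)$. The constants below may depend on $j$, but not on $\e$ or $n$.

For an integer $i$, a \emph{listed ray at time $i$} in a factor is a ray from $y_i$ to a point of $x_i\L_j(\omega_i)$. The ray from $y_i$ to $\xi$ is always listed. Call $p\in\G$ a \emph{center} if $d(po,x_uo)\le C_0n$, and there are times
$$i\in[u,u+\e n],\qquad i'\in[v-\e n,v]$$
such that, in every factor, $po$ is within $\e n+D$ of a listed ray at time $i$ and of a listed ray at time $i'$.

We claim that, for a suitable constant $C_0$, almost every trajectory in $E$ has a center for all large $n$. Let $G(t_0)\subset G_{j,\sigma}$ be the set where the distances in $(*)$ are at most $\e t$ for all $t\ge t_0$. These sets increase to $G_{j,\sigma}$. So almost every trajectory in $E$ satisfies $\P(G(t_0)\mid\mathcal I)>0$ for some $t_0$, and its shifts visit $G(t_0)$ with positive frequency in both time directions. Since $u,v\in[-n,n]$, for all large $n$ there are such visits at times $i$ and $i'$ in the two intervals above.

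In a factor with sign $+$, apply $(*)$ at time $i$ with $t=i'-i$. It gives a point on the ray from $y_{i'}$ to $\xi$, at distance at most $jn$ from $y_{i'}$, which is within $\e n$ of a listed ray at time $i$. In a factor with sign $-$, apply $(*)$ at time $i'$ in the same way. These points are the coordinates of a point $q\in X$ at distance $O(n)$ from $x_uo$. Any $p$ with $d(po,q)\le D$ is a center, and the claim follows.

Choose a center $p$ measurably when one exists, and otherwise put $p=x_u$. Under $\P$ conditioned on $E$, consider the pair
$$x=p^{-1}x_u,\qquad y=p^{-1}x_v.$$
It has radius at most $Cn$ for a constant $C$, and $x^{-1}y=\gamma_n$.

We count the possible values of $x^{-1}=x_u^{-1}p$, given $\omega_u$, when $p$ is a center. There are at most $|S|^{\e n}$ choices for $x_u^{-1}x_i$, and each determines $\omega_i$. There are then at most $(j^2+1)^r$ choices of listed rays, and $O(n^r)$ choices of points at integer distances along them. These data locate $x_u^{-1}po$ to within $O(\e n+1)$. By \eqref{growth}, there are $e^{O(\e n)+o(n)}$ possibilities in all. The same count, made from the other end, applies to $y^{-1}$ given $\omega_v$.

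The event that there is no center has probability $o(1)$, and $x$ and $y$ take at most $e^{O(n)}$ values in any case. Therefore
$$H(x\mid\omega_u)+H(y\mid\omega_v)\le O(\e n)+o(n).$$
By \eqref{cond},
\begin{align*}
H(y\mid x)&=H(\gamma_n\mid x)\ge H(\gamma_n\mid\omega_u)-H(x\mid\omega_u),\\
H(x\mid y)&=H(\gamma_n\mid y)\ge H(\gamma_n\mid\omega_v)-H(y\mid\omega_v).
\end{align*}
Thus $V_{g_n}(x,y)\ge U_n(E)-O(\e n)-o(n)$. Since $C$ does not depend on $\e$, we finish by letting $\e$ tend to zero slowly with $n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Up to a null set, partition $\Theta$ into finitely or countably many events $E_1,E_2,\dots$ of positive probability, each contained in some $E_{j,\sigma}$. Lemmas \ref{center} and \ref{dual} give, for each fixed $k$,
$$U_n(E_k)\le\log\|g_n\|_r+o(n)=o(n).$$
For an arbitrary event $E$ of positive probability we have $U_n(E)\le An$, where $A=\log\|g_1\|_1+\log|S|$. This is because $g_n\le\|g_1\|_1^n$ and $\gamma_n\in S^n$.

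Let $R_M$ be the complement of $E_1\cup\dots\cup E_M$. Conditioning on a partition into $M+1$ events lowers each entropy by at most $\log(M+1)$. So Lemma \ref{stat} gives
$$0\le U_n(\Theta)\le\sum_{k=1}^M\P(E_k)\,U_n(E_k)+An\,\P(R_M)+\log(M+1).$$
It follows that
$$\liminf_{n\to\infty}\frac{U_n(E_1)}n\ge-\frac{A\,\P(R_M)}{\P(E_1)}.$$
Letting $M\to\infty$, we find that $U_n(E_1)\ge-o(n)$. Now apply Lemma \ref{center} to $E_1$, and recall that $\log\|g_n\|_r=o(n)$.
\end{proof}

\section{The proof of the main theorem}

Let $\G$ be admissible and let $\Lambda\le\G$. As a $\Lambda$-module, $\ell^2(\G)$ is a direct sum of copies of $\ell^2(\Lambda)$. So the norms $\|\cdot\|_r$ and $\|\cdot\|_\A$ on $\C\Lambda$ may be computed in $\G$.

\begin{Pro}\label{radius}
{\it Every $f\in M_k(\C\Lambda)$ has the same spectral radius in $M_k(\A(\Lambda))$ as in $M_k(C^*_r(\Lambda))$.}
\end{Pro}

\begin{proof}
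Regard $f^n$ as a finitely supported function from $\G$ to $M_k(\C)$, and let $g_n(\gamma)$ be the operator norm of the matrix $f^n(\gamma)$. The sequence $(g_n)$ is submultiplicative. Up to constants depending only on $k$, the norm of $f^n$ in $M_k(\A(\Lambda))$ is at most $\|g_n\|_r$, and its norm in $M_k(C^*_r(\Lambda))$ is at least $\|g_n\|_2$.

By Theorem \ref{rates} and the spectral radius formula, the first spectral radius is at most the second. The reverse inequality holds because $\iota$ is a unital homomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $f\in M_k(\C\Lambda)$ is invertible over $C^*_r(\Lambda)$. Then $1-f^*f/\|f\|_r^2$ belongs to $M_k(\C\Lambda)$ and has spectral radius less than one over $C^*_r(\Lambda)$. By Proposition \ref{radius}, the same is true over $\A(\Lambda)$. So $f^*f$ is invertible over $\A(\Lambda)$. Likewise $ff^*$ is invertible there, and hence so is $f$.

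Applying this to $f-z$ for $z\in\C$ shows that the two spectra of any $f\in M_k(\C\Lambda)$ agree. Theorem \ref{nica}, with $A_0=\C\Lambda$, now shows that $\iota_*$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The group $\Lambda$ acts properly on the orbit $\G o\subset X$, so Theorem \ref{laff} applies. Together with Theorem \ref{main}, it shows that $\mu=\iota_*\circ\mu_\A$ is an isomorphism.

We also have $\mu=\lambda_*\circ\mu_{\max}$, so $\mu_{\max}\circ\mu^{-1}$ is a right inverse of $\lambda_*$.

If $\Lambda$ is torsion-free, surjectivity of $\mu$ and Atiyah's $L^2$-index theorem imply that the canonical trace is integer-valued on $K_0(C^*_r(\Lambda))$. This trace is faithful, so the only projections are $0$ and $1$. Every idempotent in a unital $C^*$-algebra is similar to a projection, which completes the proof.
\end{proof}

\end{document}
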